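\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}

\title{Painlev\'e $\tau$-functions and the Laguerre $\beta$ ensemble:\\ rational and irrational $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Forrester and Witte showed that a family of averages over the Laguerre unitary ensemble, containing the distributions of the extreme eigenvalues, consists of $\tau$-functions of Painlev\'e V. We extend this to the Laguerre $\beta$ ensemble for every rational $\beta$. The average then satisfies a monic linear differential equation, of order independent of the matrix size, whose coefficients are built from a Painlev\'e V $\tau$-function. Scaled limits give equations of the same kind at the hard edge, with Painlev\'e III coefficients, and for the Tracy--Widom law $F_\beta$, with coefficients polynomial in the Hastings--McLeod function and its derivative. Rationality is necessary: when the Laguerre parameter lies outside $\Q+\Q\beta$, the hard edge gap probability satisfies an algebraic differential equation if and only if $\beta$ is rational.
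\end{abstract}

\section{Introduction and summary}

In \cite{FW} Forrester and Witte identified certain averages over the Laguerre unitary ensemble (LUE) as $\tau$-functions of Painlev\'e V, and their hard edge limits as $\tau$-functions of Painlev\'e III. The same averages can be formed for any Dyson index $\beta$. Our aim is to determine for which $\beta$ they are still governed by Painlev\'e transcendents.

Let $\beta=2\kappa>0$ and $a>-1$. The Laguerre $\beta$ ensemble has the eigenvalue density
\begin{equation}\label{pdf}
\frac1{I_N(a)}\prod_{l=1}^N\lambda_l^ae^{-\lambda_l}\prod_{j<k}|\lambda_k-\lambda_j|^\beta,\qquad
I_N(a)=\prod_{j=0}^{N-1}\frac{\Gamma(1+(j+1)\kappa)\Gamma(a+1+j\kappa)}{\Gamma(1+\kappa)},
\end{equation}
on $\lambda_l>0$. For $s>0$, $\mu>-1$ and $\zeta=(\zeta_0,\zeta_1)\in\C^2$ we consider
\begin{equation}\label{E}
\tilde E_N^{(\beta)}(s;a,\mu;\zeta)=\Big\langle\prod_{l=1}^N\big(\zeta_0\chi_{\lambda_l<s}+\zeta_1\chi_{\lambda_l>s}\big)|\lambda_l-s|^\mu\Big\rangle .
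\end{equation}
With $\mu=0$, the choices $\zeta=(1,0)$ and $\zeta=(0,1)$ give the laws of the largest and smallest eigenvalue. The main result of \cite{FW} is that $\sigma=s\frac d{ds}\log(s^{-N\mu}\tilde E_N^{(2)})$ satisfies the $\sigma$-form of Painlev\'e V,
\begin{equation}\label{PV}
(s\sigma'')^2=\Big(\sigma-s\sigma'+2\sigma'^2+\sigma'\sum_j\nu_j\Big)^2-4\prod_j(\sigma'+\nu_j),\quad \nu=(0,-\mu,N+a,N).
\end{equation}

For $\beta=1,4$ the gap probabilities are again expressible through Painlev\'e functions \cite{TW96,Fo}, and the associated skew orthogonal polynomials are related to orthogonal ones \cite{AFNV}. For general $\beta$ there are linear differential systems whose size grows with $N$ \cite{FR}, hypergeometric formulas for integer $a$ \cite{Fo}, and a partial differential equation at the soft edge \cite{BV}. The work closest to ours is that of Rumanov. He attached a Calogero--Painlev\'e system to the soft edge for even $\beta$ \cite{Ru1}, and for $\beta=6$ reduced it to a third order linear system with Painlev\'e II coefficients \cite{Ru2}. His formula for $\beta=6$ was proved in \cite{GIKM} subject to a conjecture on an auxiliary equation; see also \cite{IP}. Hirota type identities for $\beta$ a perfect square are given in \cite{Si}. We know of no earlier Painlev\'e characterisation of \eqref{E} outside $\beta=1,2,4$.

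Suppose that $\kappa=p/q$ with $p,q$ coprime positive integers, and put
\[
D=pq+6(p-1)(q-1).
\]
Choose integers $m_0,m_1$, write $m^\pm=\max(\pm m,0)$, and define
\begin{equation}\label{par}
\begin{gathered}
\hat a=qa+q-p+m_0,\qquad \hat\mu=q\mu+q-p+m_1,\qquad \hat\zeta=\big((-1)^{q-p+m_1}\zeta_0^q,\ \zeta_1^q\big),\\
M=p(N-q)+2(p-1)(2q-1)+1+m_0^-+m_1^-,\qquad d=D+|m_0|+|m_1|.
\end{gathered}
\end{equation}
The basic choice is $m_0=m_1=0$. Other choices serve to keep $\hat a,\hat\mu>-1$, or to make $\hat\mu=0$. Set
\begin{equation}\label{ftau}
f(s)=\tilde E_N^{(\beta)}(s;a,\mu;\zeta),\qquad \tau(s)=\tilde E_M^{(2)}(qs;\hat a,\hat\mu;\hat\zeta).
\end{equation}
Thus $\tau$ is one of the Painlev\'e V $\tau$-functions of \cite{FW}. Our main result, Proposition \ref{main}, is the bilinear equation
\begin{equation}\label{bil}
\sum_{j=0}^d\binom dj\Big(\frac{-1}{pq}\Big)^jf^{(d-j)}\tau^{(j)}+\sum_{i+j<d}c_{ij}\,f^{(i)}\tau^{(j)}=0,
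\end{equation}
where the $c_{ij}$ are polynomials in $1/s,N,a,\mu$. After division by $\tau$ it is a monic linear equation for $f$ of order $d$, whose coefficients are differential polynomials in a solution of \eqref{PV}. For $\beta=2$ and $m_0=m_1=0$ it reads $f'\tau=f\tau'$. For $\beta=2k$ and for $\beta=2/k$ one has $D=k$.

The hard and soft edge limits
\begin{align}
E_\beta(t;a)&=\lim_{N\to\infty}\Pr(\lambda_{\min}>t/N),\label{hard}\\
F_\beta(t)&=\lim_{N\to\infty}\Pr\big(\lambda_{\max}<\kappa(4N+2^{4/3}N^{1/3}t)\big)\Big|_{a=\kappa-1}\label{soft}
\end{align}
exist for all $\beta>0$, by \cite{RR} and \cite{RRV} respectively. The second is the Tracy--Widom law. Proposition \ref{edge} gives, for every rational $\beta$, a nontrivial equation with polynomial coefficients
\begin{equation}\label{softeq}
\sum_{i+j\le D+|p-q|}b_{ij}(t)\,\frac{d^i}{dt^i}F_\beta(t)\;\frac{d^j}{dt^j}F_2(p^{2/3}t)=0 .
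\end{equation}
So $F_\beta$ solves a linear equation whose coefficients are polynomial in the Hastings--McLeod solution of Painlev\'e II and its derivative. A similar equation links $E_\beta(t;a)$ to the Painlev\'e III $\tau$-function $E_2(pqt;qa+q-1)$.

Call a function \emph{differentially algebraic} if it satisfies a nontrivial polynomial differential equation over $\C(t)$. Propositions \ref{edge} and \ref{irr} together show that for $a>-1$, $a\notin\Q+\Q\beta$,
\begin{equation}\label{iff}
E_\beta(\,\cdot\,;a)\ \text{is differentially algebraic}\iff\beta\in\Q .
\end{equation}
In particular \eqref{bil} has no analogue for irrational $\beta$. Some restriction on $a$ is needed in \eqref{iff}, since $E_\beta(t;0)=e^{-t}$ for all $\beta$.

The proof of \eqref{bil} was suggested by conformal field theory, although it uses no results from that subject. The insertions $\mathcal J_1,\mathcal J_2$ below are Coulomb gas forms of the doublet fields of the logarithmic $(p,q)$ models \cite{FGST,TsW}. The cancellation between nested contours at a root of unity goes back to Felder \cite{Fe}. That degenerate fields have classical monodromy at a special central charge is the idea behind \cite{ILT}, which treats the value corresponding to $\beta=2$.

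In Section 2 we derive a residue identity coupling the $\beta$ ensemble to the LUE, and in Section 3 we convert it to \eqref{bil}. Section 4 treats the two edges, and Section 5 irrational $\beta$. Section 6 records what remains open.

\section{A residue identity for rational $\beta$}

In this section $\kappa=p/q$, $N\ge q$, $s>0$, and $a,\mu$ are large and positive.

\subsection{Ordered integrals and insertions}

Let $w(x)$ be $x^a|x-1|^\mu e^{-sx}$ multiplied by $\zeta_0$ on $(0,1)$ and by $\zeta_1$ on $(1,\infty)$. For a symmetric function $g$ write
\[
[g]_N=\int_{0<\lambda_1<\dots<\lambda_N}g\prod_lw(\lambda_l)\prod_{j<k}(\lambda_k-\lambda_j)^{2\kappa}\,d\lambda,\qquad Z(s)=[1]_N .
\]
Scaling the variables in \eqref{E} gives
\begin{equation}\label{EZ}
\tilde E_N^{(\beta)}=\frac{N!}{I_N(a)}\,s^{N(a+\mu+1)+\kappa N(N-1)}Z(s).
\end{equation}
When $g$ is holomorphic, the half line may be deformed through simple paths with $0$ and $1$ held fixed. The variables stay ordered along the path, and all branches are fixed by continuity. By Stokes' theorem the integral is unchanged, because the boundary faces of the domain sweep out subsets of the hyperplanes $\lambda_j=\lambda_{j+1}$, $\lambda_j=0$, $\lambda_j=1$.

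For $k\ge1$ put $n_k=kq-1$ and $L_k=n_k((3-k)p-1)$, so that
\begin{equation}\label{L}
L_1=(q-1)(2p-1),\qquad L_2=(2q-1)(p-1),\qquad L_k<0\quad(k\ge3).
\end{equation}
Note that $L_1-L_2=q-p$ and $2L_1+2L_2-pq+2=D$. Define
\begin{gather}
H(u)=e^{-su}\Big(1+\frac ux\Big)^a\Big(1+\frac u{x-1}\Big)^\mu\prod_l\Big(1+\frac u{x-\lambda_l}\Big)^{2\kappa},\label{H}\\
Q_k=\int_{-\pi<\theta_1<\dots<\theta_{n_k}<\pi}\ \prod_{b=1}^{n_k}u_b^{1+(k-3)p}H(u_b)\prod_{b<c}|e^{\ii\theta_b}-e^{\ii\theta_c}|^{2\kappa}\,d\theta,\label{Qk}
\end{gather}
where $u_b=\epsilon e^{\ii\theta_b}$, with $\epsilon<|x|,|x-1|$ and $\epsilon\le|x-\lambda_l|$. An empty integral equals $1$.

The integrand of \eqref{Qk} is symmetric and periodic. By rotation invariance, only the part of $\prod_bH(u_b)$ of total degree $L_k$ in the $u_b$ contributes. Hence $Q_k$ does not depend on $\epsilon$, and $Q_k=0$ for $k\ge3$. For $k=1,2$ it is a homogeneous polynomial of degree $L_k$ in $s$, $1/x$, $1/(x-1)$ and the $1/(x-\lambda_l)$. Finally, for $x\notin[0,\infty)$, set
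\[
\mathcal J_k=Q_k\prod_l(x-\lambda_l)^{(2k-3)p},\qquad G_k(x)=[\mathcal J_k]_{N-(k-1)q},
\]
with $G_k=0$ for $k\ge3$.

\begin{lemma}\label{bdry}
For $k=1,2$ the function $(x(x-1))^{L_k}G_k(x)$ extends continuously to each closed half plane. As $x\to\infty$, uniformly in direction, $G_k$ has the asymptotic expansion obtained by expanding $\mathcal J_k$ in powers of $1/x$ and integrating term by term.
\end{lemma}

\begin{proof}
For $x$ in the upper half plane, move the path to the polygon $0\to(1-\ii)/2\to1$ followed by the ray $1+e^{-\ii\pi/4}\R_+$. For $\lambda$ on this path and $\operatorname{Im}x\ge0$ we have $|x-\lambda|\ge c\min(|\lambda|,|\lambda-1|)$, with $c>0$. Since $a,\mu$ are large, dominated convergence gives the continuity. For $|x|\ge3$ we also have $|x-\lambda|\ge c\max(|x|,|\lambda|)$. The remainders in the expansion of $\mathcal J_k$ are therefore bounded by the appropriate power of $|x|$ times a polynomial in the $|\lambda_l|$, and this is integrable. The lower half plane is treated by reflection.
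\end{proof}

\subsection{The jump across the real axis}

Let $G_k^\pm$ denote the boundary values from above and below.

\begin{prop}\label{jump}
On $(0,1)\cup(1,\infty)$ we have $G_2^+=G_2^-$ and $G_1^+-G_1^-=c\,w^qG_2$, where $c$ depends only on $p,q$.
\end{prop}

\begin{proof}
Fix $x$, and let $B$ be the closed disc of small radius $\epsilon$ about $x$. Then $G_k^+$ is given by a path passing below $B$. Likewise $G_k^-$ is given by a path $\Gamma$ passing above $B$, which we take to touch $B$ only at $x-\epsilon$.

Deform the lower path so that it follows $\Gamma$ up to $x-\epsilon$, runs once anticlockwise round $\partial B$, and then follows the rest of $\Gamma$. This is a limit of simple paths in which the loop is left slightly open, and the integrand is continuous in the limit. Split the integral according to the number $m$ of variables on the loop. The other variables are ordered along $\Gamma$, and their product of differences has the branch belonging to $\Gamma$. The term $m=0$ is thus $G_k^-$.

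Let $m\ge1$ and $n=n_k$. Hold the other variables $\lambda_l$ fixed, and let $H$ be \eqref{H} formed with them alone. Write the loop variables as $x+v_c$, where $v_c=\epsilon e^{\ii\vartheta_c}$ and $-\pi<\vartheta_1<\dots<\vartheta_m<\pi$. The weight of $x+v_c$ and its interaction with the $\lambda_l$ give the factor
\begin{equation}\label{one}
w(x)H(v_c)\prod_l\big(\pm(x-\lambda_l)\big)^{2\kappa}.
\end{equation}
The sign and branch depend on whether $\lambda_l$ precedes or follows the loop, but not on $c$.

Insert \eqref{Qk} with the same $\epsilon$. The remaining factors containing loop variables are $(-v_c)^{(2k-3)p}dv_c$ and
\begin{align*}
(v_{c'}-v_c)^{2\kappa}&=\epsilon^{2\kappa}|e^{\ii\vartheta_c}-e^{\ii\vartheta_{c'}}|^{2\kappa}e^{\ii\kappa(\vartheta_c+\vartheta_{c'}+\pi)}\qquad(c<c'),\\
(1-u_b/v_c)^{2\kappa}&=|e^{\ii\theta_b}-e^{\ii\vartheta_c}|^{2\kappa}e^{\ii\kappa(\theta_b-\vartheta_c)}e^{-\ii\pi\kappa\operatorname{sgn}(\theta_b-\vartheta_c)} .
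\end{align*}
The total exponent of $e^{\ii\theta_b}$ is $\rho:=1+(k-3)p+\kappa m$. That of $e^{\ii\vartheta_c}$ is $1+(2k-3)p+\kappa(m-1)-\kappa n$, which also equals $\rho$ because $\kappa(n+1)=kp$. Similarly the total power of $\epsilon$ is $(n+m)\rho$.

Let $y$ run over all $n+m$ points $u_b,v_c$, and put $\omega=e^{2\pi\ii\kappa}$. Apart from a constant and from factors independent of the angles, the integrand is now
\[
\omega^{\#\{(b,c):\,\theta_b<\vartheta_c\}}\prod_yy^\rho H(y)\prod_{\{y,y'\}}\Big|\frac{y-y'}\epsilon\Big|^{2\kappa}.
\]
Except for the first factor this is symmetric in the $n+m$ angles. Summing over the interleavings of the two ordered families gives a single ordered integral, multiplied by the Gaussian binomial coefficient $\binom{n+m}m_\omega$. Now
\[
(1-\omega^m)\binom{n+m}m_\omega=(1-\omega^{n+1})\binom{n+m}{m-1}_\omega=0,
\]
since $\omega$ is a primitive $q$th root of unity and $n+1=kq$. So the term vanishes unless $q$ divides $m$.

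Let $m=jq$. Then $n+m=n_{k+j}$ and $\rho=1+(k+j-3)p$, so the angular integral is $Q_{k+j}$. The $m$ copies of \eqref{one} supply $w(x)^{jq}\prod_l(x-\lambda_l)^{2jp}$, whatever the signs and branches. The result is a constant times $w(x)^{jq}\mathcal J_{k+j}$, regardless of how many $\lambda_l$ precede the loop. Integrating the $\lambda_l$ along $\Gamma$ gives
\[
G_k^+-G_k^-=\sum_{j\ge1}c_{kj}\,w^{jq}G_{k+j}^-,
\]
with $c_{kj}$ depending only on $p,q,k,j$. As $G_k=0$ for $k\ge3$, both assertions follow.
\end{proof}

\subsection{Orthogonality}

The weight $\hat w=w^qx^{q-p+m_0}(x-1)^{q-p+m_1}$ is of the same form as $w$, with parameters $(qs,\hat a,\hat\mu,\hat\zeta)$. Let $[\,\cdot\,]^\wedge_M$ be the ordered integral over $y_1,\dots,y_M$ with weight $\hat w$ and $\kappa=1$. Put
\[
\hat Z(s)=[1]^\wedge_M,\qquad \pi_M(x)=\Big[\prod_j(x-y_j)\Big]^\wedge_M .
\]
Heine's formula states that $\int_0^\infty\pi_M(x)x^j\hat w(x)\,dx=0$ for $0\le j<M$.

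\begin{prop}\label{res}
The coefficient of $x^{-1}$ in the large $x$ expansion of
\[
\Psi(x)=x^{L_1+m_0^+}(x-1)^{L_1+m_1^+}\pi_M(x)G_1(x)
\]
is zero.
\end{prop}

\begin{proof}
By Lemma \ref{bdry} and Proposition \ref{jump}, $R=(x(x-1))^{L_2}G_2$ is entire. Its growth shows that it is a polynomial of degree at most $p(N-q)+2L_2$. Since $L_1-L_2=q-p$,
\[
\Psi^+-\Psi^-=c\,\pi_M\,\hat w\;x^{m_0^-}(x-1)^{m_1^-}R .
\]
The polynomial $x^{m_0^-}(x-1)^{m_1^-}R$ has degree less than $M$, so $\int_0^\infty(\Psi^+-\Psi^-)\,dx=0$. By Cauchy's theorem on a large disc slit along the positive axis, this integral is $-2\pi\ii$ times the stated coefficient.
\end{proof}

\section{Application to the finite ensemble}

Let $P_r=\sum_l\lambda_l^r$ and $\hat P_r=\sum_jy_j^r$. Proposition \ref{res} relates integrals of polynomials in these power sums. The Virasoro constraints turn such integrals into derivatives with respect to $s$.

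\begin{lemma}\label{vir}
Let $a,\mu$ be large and let $g$ be a monomial in $P_1,P_2,\dots$ of degree $n$ in the $\lambda_l$. Then $[g]_N=\mathcal D_gZ$, where $\mathcal D_g$ is a differential operator in $s$ with coefficients in $\R[1/s,N,a,\mu]$. It equals $(-\partial_s)^n$ if $g=P_1^n$, and otherwise has order less than $n$.
\end{lemma}

\begin{proof}
The case $g=P_1^n$ is clear. For $r\ge1$ put $v(\lambda)=\lambda^r(\lambda-1)$ and $P_0=N$. Integration by parts along $\sum_lv(\lambda_l)\partial_{\lambda_l}$ gives, for any monomial $g$,
\begin{multline*}
s[(P_{r+1}-P_r)g]_N=\Big[\Big((r+1+a+\mu)P_r-(r+a)P_{r-1}\\
+\kappa\sum_{j\ne k}\frac{v(\lambda_j)-v(\lambda_k)}{\lambda_j-\lambda_k}\Big)g+\sum_lv(\lambda_l)\partial_{\lambda_l}g\Big]_N .
\end{multline*}
The integrand on the right is a polynomial in the power sums of degree at most $r+\deg g$. Thus $[P_{r+1}g]_N$ is a combination of integrals of lower degree, and the lemma follows by induction.
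\end{proof}

\begin{prop}\label{main}
Let $\beta=2p/q$ and fix $m_0,m_1$. There are polynomials $c_{ij}\in\R[1/s,N,a,\mu]$, depending only on $p,q,m_0,m_1$, such that the functions \eqref{ftau} satisfy \eqref{bil} for all $N\ge q$, all $\zeta\in\C^2$, and all $a,\mu$ with $a,\mu,\hat a,\hat\mu>-1$.
\end{prop}

\begin{proof}
Take $a,\mu$ large at first. By \eqref{par} and \eqref{L}, the leading power of $x$ in $\Psi$ is $2L_1+m_0^++m_1^++M-pN=d-1$. Proposition \ref{res} therefore says that the coefficient of $x^{-d}$ in
\begin{equation}\label{gen}
(1-1/x)^{L_1+m_1^+}\,Q_1\exp\sum_{r\ge1}\frac{pP_r-\hat P_r}{rx^r}
\end{equation}
integrates to zero over the $\lambda_l$ and $y_j$.

The $\lambda_l$ enter $Q_1$ only through the sums $\sum_l(x-\lambda_l)^{-r}$, $r\ge1$. So for $n\ge1$ the coefficient of $x^{-n}$ in $Q_1$ is a polynomial in $s,N,a,\mu$ and the $P_r$, of degree less than $n$ in the $\lambda_l$ and at most $L_1$ in $s$. The constant term of $Q_1$ is \eqref{Qk} with $H(u)=e^{-su}$. It is evaluated by the confluent form of the Morris integral \cite{Fo},
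\begin{multline*}
\frac1{(2\pi)^n}\int_{[-\pi,\pi]^n}\prod_be^{-\ii r\theta_b+ze^{\ii\theta_b}}\prod_{b<c}|e^{\ii\theta_b}-e^{\ii\theta_c}|^{2\kappa}d\theta\\
=z^{nr}\prod_{j=0}^{n-1}\frac{\Gamma(1+(j+1)\kappa)}{\Gamma(1+\kappa)\Gamma(1+r+j\kappa)},
\end{multline*}
with $n=q-1$ and $r=2p-1$. Hence it equals $c_0s^{L_1}$ with $c_0\ne0$.

It follows that the coefficient of $x^{-d}$ in \eqref{gen} has total degree at most $d$ in the $\lambda_l$ and $y_j$. Its monomials of degree $d$ in $P_1,\hat P_1$ alone sum to $c_0s^{L_1}(pP_1-\hat P_1)^d/d!$.

Divide by $c_0(-p)^ds^{L_1}/d!$ and apply Lemma \ref{vir} to both integrals. In the second, $\hat P_1$ acts as $-q^{-1}\partial_s$. This gives an equation of the form \eqref{bil} for $Z$ and $\hat Z$. By \eqref{EZ}, $f$ and $\tau$ differ from these by constants and powers of $s$, which alters only the $c_{ij}$. Analytic continuation in $a$ and $\mu$ completes the proof.
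\end{proof}

The proof is an algorithm for the $c_{ij}$. For even $\beta$ one has $Q_1=1$. For example, take $\beta=4$ and $m_0=m_1=0$, so that $M=2N+1$. The coefficient in \eqref{gen} is proportional to $(2P_1-\hat P_1)^2+2P_2-\hat P_2$. With $\partial_1,\partial_2$ acting on the first and second factor, we obtain
\[
\big\{s(2\partial_1-\partial_2)^2-(s+a+\mu+4N)(2\partial_1-\partial_2)+4\partial_1+a+4N\big\}\,Z\cdot\hat Z=0 .
\]

\section{Hard and soft edge scaling}

\subsection{The hard edge for general $\beta$}

In this subsection $\beta>0$ is arbitrary. Put $s=t/N$, and let $J_0(t)=\Pr(\lambda_{\min}>s)$.

\begin{lemma}\label{vit}
For $\operatorname{Re}t>0$, $J_0$ is analytic and $|J_0(t)|\le e^{|t|}$. The limit \eqref{hard} holds locally uniformly in this half plane.
\end{lemma}

\begin{proof}
Shifting the variables gives
\[
J_0=\frac{e^{-Ns}}{I_N(a)}\int_{(0,\infty)^N}\prod_l(\lambda_l+s)^ae^{-\lambda_l}\prod_{j<k}|\lambda_k-\lambda_j|^\beta d\lambda .
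\]
Let $r=|s|$ if $a\ge0$, and $r=\operatorname{Re}s$ if $a<0$. Then $|\lambda+s|^a\le(\lambda+r)^a$, so $|J_0|\le e^{N(r-\operatorname{Re}s)}\Pr(\lambda_{\min}>r)\le e^{|t|}$. Vitali's theorem gives the convergence.
\end{proof}

Write $\delta=t\,d/dt$ and $\ve_k=k(a+1)+\kappa k(k-1)$.

\begin{prop}\label{exp}
Let $a>-1$ and $a\notin\Q+\Q\beta$. As $t\to0^+$ there is an asymptotic expansion, which may be differentiated term by term,
\begin{gather}
E_\beta(t;a)\sim\sum_{k\ge0}t^{\ve_k}\Big(C_k+\sum_{j\ge1}C_{kj}t^j\Big),\label{ser}\\
C_k=\frac{\kappa^{\ve_k-k}}{k!}\prod_{j=0}^{k-1}\frac{\Gamma(1+j\kappa)\,\Gamma(1+(j+1)\kappa)\,\Gamma(-a-1-(k-1+j)\kappa)}{\Gamma(-a-j\kappa)\,\Gamma(a+1+2j\kappa)\,\Gamma(a+1+(2j+1)\kappa)}\ne0.\label{Ck}
\end{gather}
\end{prop}

\begin{proof}
\emph{A linear system.} We use a system of the type found in \cite{FR}. Put $\lambda_l=sy_l$. Let $e_n$ be the elementary symmetric functions of the $1/y_l$, and let $e_n^{(i)}$ be the same with $y_i$ omitted. Define
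\[
J_n=\langle e_n\chi_{\lambda_{\min}>s}\rangle=\frac{s^{\ve_N}}{I_N(a)}\{e_n\},\qquad \{g\}=\int_{(1,\infty)^N}g\prod_ly_l^ae^{-sy_l}\prod_{j<k}|y_k-y_j|^\beta dy.
\]
With $A_n=\sum_i(y_i-1)e_n^{(i)}$, counting monomials gives
\begin{gather*}
e_n\sum_ly_l=A_n+(N-n)e_n+(N-n+1)e_{n-1},\\
\sum_{i\ne j}\frac{(y_i-1)e_n^{(i)}}{y_i-y_j}=\Big(\binom{N-n}2+n(N-n)\Big)e_n-\binom{n+1}2e_{n+1}.
\end{gather*}
Integrating by parts along $\sum_i(y_i-1)e_n^{(i)}\partial_{y_i}$ and using the second identity, we find
\[
s\{A_n\}=(\ve_N-\ve_n)\{e_n\}-(n+1)(a+\kappa n)\{e_{n+1}\}.
\]
With the first identity this yields, for $0\le n\le N$ and $J_{-1}=J_{N+1}=0$,
\begin{equation}\label{sys}
\delta J_n=\ve_nJ_n+(n+1)(a+\kappa n)J_{n+1}-t\Big(1-\frac nN\Big)J_n-t\Big(1-\frac{n-1}N\Big)J_{n-1}.
\end{equation}

\emph{Existence of the expansion.} Estimates in this step are for $0<t\le1$ and are uniform in $N$. Since $a+\kappa n\ne0$, \eqref{sys} expresses $J_n$ through the $\delta^jJ_0$. By Lemma \ref{vit} and Cauchy's estimate, each $J_n$ is bounded and converges as $N\to\infty$.

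Choose $n_0\ge0$ with $a+\kappa n_0>0$. For $n>n_0$ we have $\ve_n>n$. As all $J_n\ge0$, \eqref{sys} then implies
\[
\frac d{dt}\big(t^{-\ve_n}e^tJ_n\big)\ge-t^{-\ve_n}e^tJ_{n-1}.
\]
Integrating over $[t,1]$ and inducting on $n$ shows that $J_n=O(t^{n-n_0})$.

Fix a large $K$ and put $\theta=K+1-n_0$. The vector $J=(J_0,\dots,J_K)$ satisfies $\delta J=(A+tB_N)J+O(t^\theta)$, where $B_N$ converges and $A$ is triangular with eigenvalues $\ve_0,\dots,\ve_K$. No two of these differ by an integer. So the homogeneous system has a fundamental matrix $U_N(t)\operatorname{diag}(t^{\ve_k})$, where $U_N$ is entire, invertible, and converges locally uniformly.

Write $J=U_N\operatorname{diag}(t^{\ve_k})\,c(t)$. Then $\delta c_k=O(t^{\theta-\ve_k})$, and $\ve_k\ne\theta$. If $\ve_k>\theta$ this gives $t^{\ve_k}c_k=O(t^\theta)$. If $\ve_k<\theta$ it gives $c_k(t)=c_k(0)+O(t^{\theta-\ve_k})$, and $c_k(0)$ converges as $N\to\infty$ by dominated convergence.

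Since $\theta$ is arbitrarily large, the limit of each $J_n$ has an expansion of the form \eqref{ser}. Its coefficients are the limits of those for finite $N$. By \eqref{sys} every $\delta^jE_\beta$ has such an expansion too, which justifies termwise differentiation.

\emph{The coefficients.} Fix $N>k$. The functions $I_N(a)J_n$ are entire in $a$ and solve \eqref{sys}. Hence the coefficient $g_k(a)$ of $s^{\ve_k}$ in $I_N(a)J_0$ is holomorphic in $a$ wherever no two of $\ve_0,\dots,\ve_N$ differ by an integer. This excludes only a discrete set.

For $k\ge1$ and $-1-2\kappa k<a<-1-2\kappa(k-1)$, the exponent $\ve_k$ is the smallest. In this range put $\lambda_l=sy_l$ for the $k$ smallest variables only. Bound the cross factors by $(\lambda_j-sy_l)^\beta\le\lambda_j^\beta$ and let $s\to0$. Dominated convergence gives
\begin{align*}
g_k(a)&=\binom NkI_{N-k}(a+2k\kappa)\int_{(1,\infty)^k}\prod_ly_l^a\prod_{i<j}|y_j-y_i|^\beta dy\\
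&=\binom NkI_{N-k}(a+2k\kappa)\prod_{j=0}^{k-1}\frac{\Gamma(1+j\kappa)\Gamma(1+(j+1)\kappa)\Gamma(-a-1-(k-1+j)\kappa)}{\Gamma(1+\kappa)\Gamma(-a-j\kappa)},
\end{align*}
by Selberg's integral \cite{Fo} in the variables $1/y_l$. This formula continues analytically to our value of $a$. Also $g_0=I_N(a)$. Finally \eqref{pdf} and Stirling's formula give
\[
\frac{I_{N-k}(a+2k\kappa)}{I_N(a)}\sim\frac{\Gamma(1+\kappa)^k(\kappa N)^{\ve_k-k}}{\prod_{i=0}^{2k-1}\Gamma(a+1+i\kappa)} .
\]
Therefore $N^{-\ve_k}g_k(a)/I_N(a)$ tends to \eqref{Ck}.
\end{proof}

\subsection{The limiting equations}

Let $u$ be the Hastings--McLeod solution of $u''=2u^3+tu$. We use three known facts.
\begin{itemize}
\item $F_2'/F_2=u'^2-tu^2-u^4$ \cite{TW94}.
\item For $\beta=2$ the limit \eqref{soft} holds locally uniformly together with all $t$-derivatives \cite{Bo}.
\item The functions $u,u'$ are algebraically independent over $\C(t)$, as holds for every transcendental solution of this equation \cite{UW}.
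\end{itemize}

\begin{prop}\label{edge}
Let $\beta=2p/q$.

{\rm(i)} There are polynomials $b_{ij}$, not all zero, for which \eqref{softeq} holds in the sense of distributions. Divided by $F_2(p^{2/3}t)$, it is a nontrivial linear equation for $F_\beta$ with coefficients polynomial in $t$, $u(p^{2/3}t)$ and $u'(p^{2/3}t)$. It holds classically away from the isolated zeros of its leading coefficient.

{\rm(ii)} For $a>-1$ there are polynomials $b_{ij}$, not all zero, with
\[
\sum_{i+j\le D+|p-q|+p-1}b_{ij}(t)\,\frac{d^i}{dt^i}E_\beta(t;a)\;\frac{d^j}{dt^j}E_2(pqt;qa+q-1)=0\qquad(t>0).
\]
If $a$ is irrational, this is a nontrivial linear equation for $E_\beta$.

{\rm(iii)} For every $a>-1$, $E_\beta(\,\cdot\,;a)$ is differentially algebraic.
\end{prop}

\begin{proof}
Throughout we take $\mu=0$ and $m_1=p-q$, so that $\hat\mu=0$.

(i) Take $\zeta=(1,0)$, $a=\kappa-1$ and $m_0=0$. Then $\hat a=0$ and $\hat\zeta=(1,0)$. Substitute $s=\kappa(4N+2^{4/3}N^{1/3}t)$. We have $f\to F_\beta(t)$ boundedly. Since $M=pN+O(1)$, we have $\tau\to F_2(p^{2/3}t)$ with all derivatives.

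Multiply \eqref{bil} by a power of $s$. Its coefficients become polynomials in $t$ and $N^{\pm1/3}$, not all zero. Divide by the highest power of $N^{1/3}$ present and let $N\to\infty$. This gives \eqref{softeq}, with $b_{ij}$ the coefficients of that power.

Differentiation raises the degree in $u'$ of a polynomial in $t,u,u'$ by at most one. So $F_2^{(j)}/F_2$ is such a polynomial of degree exactly $2j$ in $u'$. The $F_2^{(j)}$ are therefore linearly independent over $\C(t)$, and the coefficient of some derivative of $F_\beta$ is not identically zero. The last assertion is the usual regularity for linear equations with analytic coefficients.

(ii) Take $\zeta=(0,1)$, $m_0=p-1$ and $s=t/N$. Then $\hat a=qa+q-1>-1$ and $qs\sim pqt/M$. The equation follows as in (i), now using Lemma \ref{vit}.

If $a$ is irrational, Proposition \ref{exp} applies to $E_2(\,\cdot\,;\hat a)$. Suppose this function satisfied $\sum_{j\ge0}t^jp_j(\delta)E_2=0$ with polynomials $p_j$ and $p_0\ne0$. Its exponents $\ve_k$ are distinct modulo the integers and $C_k\ne0$, so $p_0(\ve_k)=0$ for every $k$, which is impossible. Its derivatives are thus linearly independent over $\C(t)$, and we conclude as before.

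(iii) Keep the parameters of (ii), and let $\sigma$ be the solution of \eqref{PV} attached to $\tau$. Differentiating \eqref{PV} shows that $\sigma'''$ is a polynomial in $1/s,\sigma,\sigma',\sigma''$ of bounded degree; this is trivial if $\sigma''\equiv0$. By \eqref{bil}, each of the $d+5$ functions $f,\dots,f^{(d+4)}$ is then a polynomial in the $d+4$ functions
\[
1/s,\ \sigma,\ \sigma',\ \sigma'',\ f,\dots,f^{(d-1)},
\]
of degree bounded independently of $N$. A count of monomials shows that $f,\dots,f^{(d+4)}$ satisfy a nonzero polynomial relation with constant coefficients, also of bounded degree. Rewrite it in the variable $t$ and normalise its largest coefficient to be $1$. Along a subsequence the coefficients converge, and Lemma \ref{vit} gives a nonzero relation for $E_\beta$.
\end{proof}

\section{Irrational $\beta$}

\begin{prop}\label{irr}
Let $\beta$ be irrational, $a>-1$ and $a\notin\Q+\Q\beta$. Then $E=E_\beta(\,\cdot\,;a)$ is not differentially algebraic.
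\end{prop}

\begin{proof}
Suppose that it is. Then so is $\delta E/E$, and hence $E$ satisfies an equation that is homogeneous, of degree $r$ say. Write it as $\sum_{j\ge0}t^j\mathcal P_j(E,\delta E,\dots)=0$ with $\mathcal P_0\ne0$. Let
\[
\mathcal P_0=\sum c_{j_1\dots j_r}\prod_i\delta^{j_i}E,\qquad P(X_1,\dots,X_r)=\sum c_{j_1\dots j_r}\prod_iX_i^{j_i}\ne0,
\]
with $c$ symmetric. Insert \eqref{ser}. As $1,a,\kappa$ are linearly independent over $\Q$, an exponent $j+\sum_i\ve_{k_i}$ determines $j$, $\sum k_i$ and $\sum k_i^2$. The terms with $j=0$ give, for all $n,n'$,
\begin{equation}\label{sph}
\sum_{\sum k_i=n,\ \sum k_i^2=n'}P(\ve_{k_1},\dots,\ve_{k_r})\,C_{k_1}\cdots C_{k_r}=0 .
\end{equation}

Let $\mathcal C$ be the finite set of multisets $l$ of $r$ integers with a prescribed sum and sum of squares. Let $R_l(K)$ be the polynomial $P(\ve_{K+l_1},\dots,\ve_{K+l_r})$ multiplied by the number of orderings of $l$. We shall show that $R_l\equiv0$ for every $l\in\mathcal C$. Since $\mathcal C$ is arbitrary, $P$ then vanishes on the grid $\{\ve_k\}_{k\ge0}^r$. This forces $P=0$, a contradiction. By a shift of $K$ we may assume that all $l_i\ge0$.

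By \eqref{Ck} and the reflection formula, $C_{k+1}/C_k=T\gamma(k)$, where
\begin{gather*}
T=-\frac{\sin\pi(a+(k-1)\kappa)\,\sin\pi(a+k\kappa)}{\sin\pi(a+(2k-1)\kappa)\,\sin\pi(a+2k\kappa)},\\
\begin{split}
\gamma(k)=\frac{\kappa^{a+2k\kappa}}{k+1}&\cdot\frac{\Gamma(1+k\kappa)\,\Gamma(1+(k+1)\kappa)}{\Gamma(a+1+2k\kappa)\,\Gamma(a+1+(2k+1)\kappa)}\\
&\cdot\frac{\Gamma(a+2+(k-1)\kappa)\,\Gamma(a+1+k\kappa)}{\Gamma(a+2+(2k-1)\kappa)\,\Gamma(a+2+2k\kappa)} .
\end{split}
\end{gather*}
Here $T$ is a nonzero rational function of $e^{\ii\pi\kappa k}$. Put $h_l(K)=\prod_i\prod_{0\le j<l_i}\gamma(K+j)$. Take $k_i=K+l_i$ in \eqref{sph}, divide by $C_K^r$, and clear denominators. For all large integers $K$ we obtain
\begin{equation}\label{rel}
\sum_{l\in\mathcal C}R_l(K)\,T_l(e^{\ii\pi\kappa K})\,h_l(K)=0,
\end{equation}
where the $T_l$ are nonzero polynomials.

By Stirling's formula, $K^{4\kappa j}\gamma(K+j)/\gamma(K)$ has an asymptotic power series in $1/K$ with nonzero constant term. The sums $\sum_il_i$ and $\sum_i\binom{l_i}2$ are constant on $\mathcal C$. So for a fixed $l^*\in\mathcal C$, each $h_l/h_{l^*}$ has an asymptotic series $\hat h_l\in\C[[1/K]]$ with nonzero constant term.

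The formal series $\sum_lR_l(K)T_l(z)\hat h_l(K)$ has coefficients in $\C[z]$, and it must vanish. Otherwise, by \eqref{rel}, its leading coefficient would be a nonzero polynomial tending to $0$ along $z=e^{\ii\pi\kappa K}$, although these points are dense in the unit circle. Fix $z$ with all $T_l(z)\ne0$. It now suffices to prove that the $\hat h_l$ are linearly independent over $\C(K)$.

Let $S$ be the shift $K\mapsto K+1/\kappa$. It multiplies $\gamma$, and hence each $\hat h_l$, by a rational function. The only Laurent series in $1/K$ fixed by $S$ are the constants. Suppose there is a linear relation, and take one with fewest terms. Divide it by one of its terms, apply $S$, and subtract. By minimality every term is then fixed by $S$. Thus $\hat h_l/\hat h_{l'}$ is a rational function $\phi$ for some $l\ne l'$.

The meromorphic function $h_l/(\phi h_{l'})$ is multiplied under $S$ by a rational function with expansion $1$, so it is periodic. It tends to $1$ as $K\to+\infty$. Hence $h_l/h_{l'}=\phi$.

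On the other hand $h_l/h_{l'}=\prod_j\gamma(K+j)^{\nu_j}$, with integers $\nu_j$ not all zero. Take the largest $j$ with $\nu_j\ne0$, and consider the poles of $\Gamma(1+(K+j+1)\kappa)$. No other gamma function in the product is singular at these points, because $\kappa\notin\Q$ and $a\notin\Q+\Q\kappa$. So $h_l/h_{l'}$ has infinitely many zeros or poles and is not rational. This contradiction completes the proof.
\end{proof}

The proof of Proposition \ref{edge}(iii) used only Lemma \ref{vit}, equation \eqref{PV}, and the form of \eqref{bil}. Hence, for $\beta$ and $a$ as in Proposition \ref{irr}, the law of the smallest eigenvalue satisfies no monic linear equation whose coefficients are polynomials in $1/s$ and a solution of \eqref{PV} and its derivatives, with order and degrees bounded in $N$.

\section{Concluding remarks}

Three matters are left open. First, we have not shown that the order $D$ is minimal. We expect the least order of a linear equation with Painlev\'e coefficients to be $pq$, which equals $D$ when $p=1$ or $q=1$.

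Second, the edge equations are obtained as leading terms of \eqref{bil} and not in closed form. Their orders are raised by the choice $\hat\mu=0$, made so that the partner is a gap probability. For $\beta=6$, for instance, \eqref{softeq} has order at most five, and we do not claim to have recovered the third order system of \cite{Ru2}.

Third, the equivalence \eqref{iff} is proved only at the hard edge, and only for $a\notin\Q+\Q\beta$. We conjecture that $F_\beta$ is not differentially algebraic for any irrational $\beta$. The method of Section 5 would require control of all the exponentially small terms in its right tail.

\end{document}
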